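\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Well-posedness of Kinetic Diffusion Processes\\ with Half Differentiable Forces}
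\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many derivatives a force needs for the Newton and Langevin equations to be well posed in the sense of DiPerna and Lions. For a bounded, time-dependent force in $L^2_t(H^s_x)$ with $s>1/2$, and for any additive Gaussian noise, including none, we prove existence and uniqueness of the flow and of bounded probability solutions of the associated Vlasov or Fokker-Planck equation. Below $1/2$ we construct counterexamples, even with H\"older continuous forces. Without noise, earlier results required one derivative, or $3/4$ of a derivative for autonomous forces. For non-degenerate noise, we show that $1/2$ is also the critical H\"older exponent for pathwise uniqueness from every initial point. The main tool is a velocity averaging inequality along non-smooth trajectories, proved by induction on scales.
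\end{abstract}

\section{Introduction}

The purpose of this article is to find the exact regularity that a force $F:[0,T]\times\R^d\to\R^d$ must have for the system
\begin{equation}\label{eq:intro}
dX_t=V_t\,dt,\qquad dV_t=F(t,X_t)\,dt+\sigma\,dW_t,\qquad t\in[0,T],
\end{equation}
to be well posed. Here $\sigma$ is a constant matrix, which may be degenerate. The case $\sigma=0$ is Newton's equation, and then the law of $(X,V)$ solves the linear Vlasov equation.

Below Lipschitz regularity, the natural framework is that of DiPerna and Lions \cite{DL} and Ambrosio \cite{Amb}, where uniqueness is sought among solutions whose laws have bounded densities. It was carried over to diffusions by Figalli \cite{Fig}, Le Bris and Lions \cite{LBL} and Trevisan \cite{Tre}. Our starting point is the last of these papers. It contains a superposition principle, which identifies solutions of Fokker-Planck equations with marginals of processes, and a well-posedness theorem for degenerate diffusions whose drift has one weak derivative.

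For a general drift, that derivative cannot be spared \cite{Dep}. Kinetic equations, however, were one of the motivations of the theory, and they have more structure. Champagnat and Jabin \cite{CJ} discovered that $F\in H^{3/4}\cap L^\infty$ is enough when $\sigma=0$ and $F$ does not depend on time. To our knowledge, the optimal exponent has remained unknown since then, and for Newton's equation with a general time-dependent force no result was available below one derivative.

We prove that the optimal exponent is $1/2$, and that neither a dependence on time nor the noise affects it. The work has two parts.

The first part concerns well-posedness. Theorem \ref{thm:degenerate} gives pathwise uniqueness among solutions with bounded densities, for locally bounded $F\in L^2_t(H^s_{\loc})$ with $s>1/2$ and for every $\sigma$. Under the usual growth conditions, it yields a unique flow, Lipschitz on sets of almost full measure, and uniqueness for the Fokker-Planck equation. It also covers rough magnetic fields, and geodesics of Lipschitz metrics of class $H^{1+s}_{\loc}$. When $\sigma$ is invertible and $F$ is H\"older continuous with exponent $s>1/2$, Theorem \ref{thm:elliptic} gives pathwise uniqueness from every initial point. The previously known exponent was $2/3$.

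The usual commutator estimates consume a full derivative of the drift, and we do not use them. We rely instead on the fact that a moving particle averages the force. Along straight lines this gains half a derivative, by the velocity averaging lemma. The difficulty is to obtain the same gain along trajectories which are not known to depend continuously on their initial data, or even to be determined by them. This is the object of Proposition \ref{prop:averaging}, our main technical result.

The second part concerns optimality. Theorem \ref{thm:sharp}, proved in Appendix \ref{app}, provides forces which are H\"older continuous with every exponent below $1/2$ and for which uniqueness fails. For $\sigma=0$ and $d\ge2$ they can be taken autonomous. Together, the two parts show that the critical exponent for bounded forces in $L^p_t(W^{s,p}_x)$ is
\[ s=\max\{1/p,\,1/2\},\qquad 1<p\le\infty, \]
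which tends to the one derivative of DiPerna and Lions as $p\downarrow1$. We do not decide what happens exactly at the critical exponent.

\section{Kinetic diffusions and their equivalent descriptions}\label{sec:descriptions}

In Section \ref{sec:definitions} we fix the class of equations and the notions of solution. In Section \ref{sec:transfer} we recall why pathwise uniqueness is all that has to be proved.

\subsection{Definitions and basic facts}\label{sec:definitions}

We write $z=(x,v)\in\R^{2d}$ for points of phase space, $\Leb^{2d}$ for Lebesgue measure and $|J|$ for the length of an interval $J$. We allow drifts more general than the one in \eqref{eq:intro}, namely
\begin{equation}\label{eq:drift}
b(t,x,v)=\Phi(v)F(t,x)+G(t,x,v).
\end{equation}
The following assumptions are in force throughout:
\begin{enumerate}[(i)]
\item $F:[0,T]\times\R^d\to\R^m$ is Borel and locally bounded;
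\item $\Phi\in C^2(\R^d;\R^{d\times m})$;
\item $G:[0,T]\times\R^{2d}\to\R^d$ is Borel, locally bounded, and locally Lipschitz in $z$, uniformly in $t$;
\item $\sigma\in\R^{d\times d}$ is constant.
\end{enumerate}
The choice $\Phi=\mathrm{Id}$, $G=-\gamma v$ gives the Langevin equation with friction. The Lorentz force $E+v\times B$ corresponds to $F=(E,B)$ and $\Phi$ affine. The geodesic equation corresponds to $\Phi$ quadratic, with the Christoffel symbols as $F$.

\begin{definition}[regular solutions]
A solution is a continuous adapted process $Z=(X,V)$, on a filtered probability space carrying a Wiener process $W$ for that filtration, such that
\begin{equation}\label{eq:sde}
X_t=X_0+\int_0^tV_{t'}\,dt',\qquad V_t=V_0+\int_0^t b(t',Z_{t'})\,dt'+\sigma W_t,\qquad t\in[0,T].
\end{equation}
It is regular if, for some constant $M$, the law of $Z_t$ is at most $M\Leb^{2d}$ for every $t\in[0,T]$. Pathwise uniqueness holds in a class of solutions if any two of its members, with the same filtered space, the same $W$ and the same initial value, coincide a.s.
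\end{definition}

The generator is $\cL=v\cdot\nabla_x+b\cdot\nabla_v+\frac12\sigma\sigma^*:\nabla_v^2$.

\begin{definition}[solutions of the FPE]
A narrowly continuous curve $(\nu_t)_{t\in[0,T]}$ of probability measures on $\R^{2d}$ solves the Fokker-Planck equation (FPE) if $\int_0^T\!\int(|v|+|b|)\,d\nu_t\,dt<\infty$ and $\partial_t\nu_t=\cL^*\nu_t$ in the sense of distributions. It is regular if $\nu_t\le M\Leb^{2d}$ for some $M$ and every $t$.
\end{definition}

The two notions are linked by the superposition principle.

\begin{theorem}[{\cite[Theorem 2.5]{Tre}}]\label{thm:sp}
Every solution of the FPE is the curve of one-time marginals of a solution of the martingale problem for $\cL$.
\end{theorem}

By \cite[Proposition 5.4.6]{KS}, it is then also the curve of marginals of a solution of \eqref{eq:sde}.

\subsection{From pathwise uniqueness to FPE's and flows}\label{sec:transfer}

For existence we use the customary conditions
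\begin{equation}\label{eq:growth}
|b(t,z)|\le C(1+|z|),\qquad \div_v b\ge -C\quad\text{in the sense of distributions.}
\end{equation}
They hold for \eqref{eq:intro} whenever $F$ is bounded.

\begin{proposition}\label{prop:transfer}
Assume \eqref{eq:growth} and pathwise uniqueness for regular solutions. Let $\bar u$ be a bounded probability density with finite first moment. Then:
\begin{enumerate}[i)]
\item there exists a regular solution of \eqref{eq:sde} with initial density $\bar u$;
\item there is a Borel map $\bZ$, the flow, such that every such solution equals $\bZ(Z_0,W)$ a.s.;
\item the FPE has exactly one regular solution starting from $\bar u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $b^n$ be mollifications of $b$ in $z$, and let $Z^n$ solve \eqref{eq:sde} with drift $b^n$ and initial density $\bar u$. For fixed noise, $Z_0\mapsto Z^n_t$ is a diffeomorphism with Jacobian at least $e^{-CT}$. Hence the density of $Z^n_t$ is bounded by $M=e^{CT}\|\bar u\|_\infty$. Gronwall's lemma gives $\sup_t|Z^n_t|\le C'(1+|Z_0|+\sup_t|W_t|)$, and so the laws of $(Z^n,W)$ are tight.

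Along a subsequence and on a suitable space, these pairs converge a.s.\ to some $(Z,W)$. The density bound passes to the limit, as does the independence of the future increments of $W$ from the past. For bounded continuous $\tilde b$,
\[ \E\int_0^T\one_{\{|Z^n_t|\le R\}}\,|b^n-\tilde b|(t,Z^n_t)\,dt\le M\|b^n-\tilde b\|_{L^1([0,T]\times B_R)}, \]
and the same holds for $Z$ and $b$. Taking $\tilde b$ close to $b$, we see that the drift integrals converge in probability. This proves i). By It\^o's formula, the marginals of $Z$ solve the FPE.

Statement ii) is the argument of Yamada and Watanabe \cite[\S5.3.D]{KS}. Two regular solutions with initial density $\bar u$ can be realized on one space, with common $(Z_0,W)$ and conditionally independent given $(Z_0,W)$. Their individual laws do not change, so they are still regular, and therefore coincide. The conditional law of $Z$ given $(Z_0,W)$ is thus a Dirac mass, which does not depend on the solution. Finally, iii) follows from ii) and Theorem \ref{thm:sp}.
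\end{proof}

\section{Well-posedness results}\label{sec:wp}

Section \ref{sec:formal} explains informally where the exponent $1/2$ comes from, and Section \ref{sec:norms} introduces the norms that we use. The results are stated and compared with the literature in Section \ref{sec:statements}. Section \ref{sec:averaging} contains the averaging inequalities, and Section \ref{sec:proofs} completes the proofs.

\subsection{Velocity averaging and the exponent $1/2$}\label{sec:formal}

Let $f(t,x)$ have spatial frequencies of size $\lambda$. The velocity averaging lemma \cite{GLPS}, in dual form, says that
\begin{equation}\label{eq:free}
\int_{|v|\le R}\int\Big|\int_0^Tf(t,x+tv)\,dt\Big|^2dx\,dv\le C\lambda^{-1}\|f\|_{L^2_{t,x}}^2 .
\end{equation}
Let $F_j$ be the part of $F$ at frequency $2^j$. If \eqref{eq:free} held along the true trajectories, then $\int F_j(t,X_t)\,dt$ would have size $2^{-j(s+1/2)}$. For $s>1/2$, the force would act like a Lipschitz one.

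We reach this conclusion by a bootstrap. Suppose that these integrals have size $2^{-j\beta}$ for some $\beta<1$; to begin with, we may take $\beta$ close to $s$. Two trajectories which start at distance about $1/\lambda$ then differ by an almost affine function of time, during a time of order $\lambda^{\beta-1}$. We show that this property alone implies \eqref{eq:free} on such a time interval, up to a factor $\lambda^\eps$. Adding the contributions of $\lambda^{1-\beta}$ intervals, we find that $\beta$ can be replaced by any number smaller than
\[ s+\beta/2 . \]
The fixed point of this map is $2s$, which exceeds $1$ exactly when $s>1/2$.

\subsection{Norms along paths}\label{sec:norms}

Let $J$ be a compact interval. For integrable $g$, absolutely continuous scalar $\varphi$ and $r\in C^1(J;\R^d)$, we put
\[ \|g\|_{*,J}=\sup_{[t,t']\subseteq J}\Big|\int_t^{t'}g\Big|,\qquad
\|\varphi\|_{BV(J)}=\sup_J|\varphi|+\int_J|\dot\varphi|,\qquad
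[r]_J=\sup_J|r|+|J|\sup_J|\dot r| . \]
Integration by parts and the Leibniz rule give
\begin{equation}\label{eq:algebra}
\|\varphi g\|_{*,J}\le\|\varphi\|_{BV(J)}\|g\|_{*,J},\qquad \|\varphi\psi\|_{BV(J)}\le\|\varphi\|_{BV(J)}\|\psi\|_{BV(J)} .
\end{equation}
If $J$ is divided into $2^q$ equal intervals $J_i$, then
\begin{equation}\label{eq:chaining}
\|g\|_{*,J}^2\le 8(q+1)\sum_{B}\Big|\int_Bg\Big|^2+8\max_i\|g\|_{*,J_i}^2,
\end{equation}
where $B$ runs over the dyadic subintervals of $J$ of generations $0,\dots,q$. Indeed, each union $J_1\cup\dots\cup J_n$ consists of at most $q+1$ such intervals. This is the argument of Rademacher and Menshov.

For $f=f(t,x)$ we write $\|f\|_J$ for the norm in $L^2(J\times\R^d)$, and $f(\cdot,X)$ for the function $t\mapsto f(t,X(t))$. Fourier transforms and derivatives $\partial^\alpha$ are taken in $x$. If $\hat f(t,\cdot)$ is supported in $\{|\xi|\le2\lambda\}$, we have Bernstein's inequalities
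\begin{equation}\label{eq:bernstein}
\|\partial^\alpha f\|_J\le(2\lambda)^{|\alpha|}\|f\|_J,\qquad \|\partial^\alpha f(t,\cdot)\|_\infty\le(2\lambda)^{|\alpha|}\|f(t,\cdot)\|_\infty .
\end{equation}

\begin{lemma}\label{lem:taylor}
Let $f\in L^2(J\times\R^d;\R^m)$ have its spectrum in $\{|\xi|\le2\lambda\}$. Let $X$ be a continuous path and $P$ a bounded matrix-valued function on $J$. If $[r]_J\le\theta/\lambda$ with $\theta\le1$, then
\[ \big\|P\,\big(f(\cdot,X+r)-f(\cdot,X)\big)\big\|_{*,J}\le\theta\sum_{\alpha\ne0}\frac{\lambda^{-|\alpha|}}{\alpha!}\|P\,\partial^\alpha f(\cdot,X)\|_{*,J}. \]
\end{lemma}

\begin{proof}
Since $\|f(t,\cdot)\|_\infty\le C\lambda^{d/2}\|f(t,\cdot)\|_2$, by \eqref{eq:bernstein} the Taylor series $\sum_\alpha\partial^\alpha f(\cdot,X)r^\alpha/\alpha!$ converges to $f(\cdot,X+r)$ in $L^1(J)$. By \eqref{eq:algebra}, $\|r^\alpha\|_{BV(J)}\le\theta\lambda^{-|\alpha|}$ for $\alpha\neq0$. Apply \eqref{eq:algebra} once more to each term.
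\end{proof}

\subsection{Well-posedness: statement of results}\label{sec:statements}

Our first result makes no assumption on the noise, and no assumption of regularity in time.

\begin{theorem}[possibly degenerate noise]\label{thm:degenerate}
Let $F\in L^2_t(H^s_{\loc})$ for some $s>1/2$. Then pathwise uniqueness holds for regular solutions of \eqref{eq:sde}.

If \eqref{eq:growth} also holds, then all the conclusions of Proposition \ref{prop:transfer} are true. Moreover, for almost every path $\omega$ of $W$, the map $z\mapsto\bZ(z,\omega)\in C([0,T];\R^{2d})$ is Lipschitz on sets whose $\bar u$-measure is arbitrarily close to $1$.
\end{theorem}

With non-degenerate noise, no condition on the densities is needed.

\begin{theorem}[non-degenerate noise]\label{thm:elliptic}
Let $\sigma$ be invertible and $F\in L^\infty_t(C^s_{\loc})$ for some $s>1/2$. Then pathwise uniqueness holds in the class of all solutions of \eqref{eq:sde}. If $b$ has at most linear growth, there is a unique strong solution from every initial point.
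\end{theorem}

The exponent in both theorems is optimal.

\begin{theorem}[sharpness]\label{thm:sharp}
Let $d\ge1$, $\sigma\in\R^{d\times d}$ and $T=2$. For each of the following properties, there is a bounded force $F(t,x)$, which is a gradient in $x$ and has that property, such that pathwise uniqueness fails for regular solutions of \eqref{eq:intro}:
\begin{enumerate}[(A)]
\item $F\in C^s([0,T]\times\R^d)$ for every $s<1/2$;
\item $F\in L^p_t(C^s_x)$ for all $p\ge1$ and $s\in(0,1/p)$.
\end{enumerate}
If $\sigma=0$, the FPE has two different regular solutions with the same initial datum. If $\sigma=0$ and $d\ge2$, there is also a time-independent force, not necessarily a gradient, with property (A) and with both kinds of non-uniqueness.
\end{theorem}

\begin{corollary}\label{cor:threshold}
Let $1<p\le\infty$ and $0<s<1$. For locally bounded $F\in L^p_t(W^{s,p}_{\loc})$, pathwise uniqueness for regular solutions holds if $s>\max\{1/p,1/2\}$, and fails in general if $s<\max\{1/p,1/2\}$.
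\end{corollary}

\begin{proof}
If $p\le2$, then locally $|F(t,x)-F(t,y)|^2\le C|F(t,x)-F(t,y)|^p$. Comparing Gagliardo seminorms, we get $F\in L^2_t(H^{sp/2}_{\loc})$. If $p>2$, then $F\in L^2_t(H^{s'}_{\loc})$ for all $s'<s$. The positive statement thus follows from Theorem \ref{thm:degenerate}. The negative one follows from Theorem \ref{thm:sharp}, because $C^{s'}\subseteq W^{s,p}_{\loc}$ for $s'>s$.
\end{proof}

The next consequence requires no regularity of the solution. It therefore applies to weak solutions of nonlinear Vlasov systems, as soon as their force satisfies the assumptions.

\begin{corollary}\label{cor:casimir}
In Theorem \ref{thm:degenerate}, assume \eqref{eq:growth}, $\sigma=0$ and $\div_vb=0$. Let $u$ be a regular solution of the FPE whose initial datum has finite first moment. Then $\int\psi(u_t)\,dz$ is constant in time, for every convex $\psi:[0,\infty)\to[0,\infty)$ with $\psi(0)=0$.
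\end{corollary}

\begin{proof}
The densities of the approximations in the proof of Proposition \ref{prop:transfer} are rearrangements of $u_0$. By uniqueness they converge weakly to $u_t$, so $\int\psi(u_t)\le\int\psi(u_0)$. Reversing time on $[0,t]$ and changing $v$ into $-v$ gives an equation of the same type, and hence the opposite inequality.
\end{proof}

\begin{remark}[comparison with existing literature]
For $\sigma=0$ and time-dependent forces, well-posedness is known when $\nabla F$ is integrable \cite{DL}, a measure \cite{Bou}, or a singular integral of a measure \cite{BBC}. These results concern the endpoint $p=s=1$ of Corollary \ref{cor:threshold} and are not contained in ours. For degenerate noise, \cite[Theorem 3.1]{Tre} also requires one derivative of the drift, while it allows a variable diffusion matrix, which we do not.

The closest earlier work is \cite{CJ}. It treats autonomous forces in $H^{3/4}\cap L^\infty$, by combining the method of Crippa and De Lellis \cite{CDL} with cancellations in the time integral of the force. It also shows that the resulting quantitative estimate can fail below half a derivative, but gives no example of non-uniqueness. The idea of exploiting such cancellations comes from there. It was also used by Jabin and Masmoudi \cite{JM}, for fields solving Maxwell's equations in vacuum. For $d=1$, continuous autonomous forces are covered by \cite{BD}, so the restriction $d\ge2$ at the end of Theorem \ref{thm:sharp} is necessary. Uniqueness below one derivative has recently been studied for \emph{random} H\"older vector fields \cite{CHR}. In our positive results the force is arbitrary.

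For invertible $\sigma$, strong well-posedness was known with $2/3$ of a derivative in $x$ \cite{CdR,WZ,FFPV}. Those papers allow a rough dependence on $v$, whereas Theorem \ref{thm:elliptic} uses the structure \eqref{eq:drift}.

As for the techniques, measuring a drift through its integrals along a path goes back to Davie \cite{Dav} and Catellier and Gubinelli \cite{CG}. In the presence of a bounded force, the classical averaging lemma gains only $1/4$ of a derivative \cite{DLM}. The induction on scales by which we recover $1/2$ follows a pattern familiar in harmonic analysis, see e.g.\ \cite{Guth}. The counterexamples are based on stochastic acceleration \cite{KP}, organized in a cascade of random layers in the spirit of \cite{HR}.
\end{remark}

\subsection{Averaging inequalities}\label{sec:averaging}

We first isolate the property of a family of trajectories which replaces the explicit formula $x+tv$.

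\begin{definition}[rigid families]
Let $\lambda,\Lambda\ge1$ and let $I$ be a compact interval. A set $\Gamma\subseteq C^1(I;\R^d)$ is $(\lambda,\Lambda)$-rigid if, for all $X,Y\in\Gamma$, all compact intervals $J\subseteq I$ and all $t_0\in J$,
\begin{equation}\label{eq:rigid}
|(X-Y)(t_0)|+|J|\,|(\dot X-\dot Y)(t_0)|\le\frac\Lambda\lambda\qquad\Longrightarrow\qquad|J|\,\osc_J(\dot X-\dot Y)\le\frac1{2\lambda}.
\end{equation}
\end{definition}

The conclusion of \eqref{eq:rigid} implies that, on $J$,
\begin{equation}\label{eq:rigid2}
X-Y=h+r,\qquad h\text{ the affine map tangent to $X-Y$ at }t_0,\qquad [r]_J\le1/\lambda .
\end{equation}
Let $\cB_\lambda$ be the space of real $f\in L^2(I\times\R^d)$ with spectrum in $\{\lambda/2\le|\xi|\le2\lambda\}$.

\begin{proposition}[averaging along rigid families]\label{prop:averaging}
For every $\eps>0$ there is $\Lambda=\Lambda(d,\eps)$ with the following property. Let $\Lambda/\lambda\le|I|\le1$, and let $\Gamma$ be a $(\lambda,\Lambda)$-rigid family on $I$ whose paths satisfy $|\dot X|\le R$. Let $\mu$ be a Borel measure concentrated on $\Gamma$, whose image under $X\mapsto(X,\dot X)(\min I)$ is at most $\Leb^{2d}$. Then
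\[ \int\|f(\cdot,X)\|_{*,I}^2\,d\mu(X)\le C(d,\eps,R)\,\lambda^{\eps-1}\|f\|_I^2\qquad\text{for every }f\in\cB_\lambda . \]
\end{proposition}

\begin{proof}
Let $q\ge1$ be an integer, to be chosen at the end, and put
\[ L=2^q,\qquad \Lambda=4L,\qquad\delta=L/\lambda . \]
In Steps 1--3, constants $C$ depend on $d$ only.

For an interval $J\subseteq I$ with left endpoint $t_J$, put $|X|_J=|X(t_J)|+|J||\dot X(t_J)|$. Choose a maximal subset $\Gamma_J\subseteq\Gamma$ whose elements have mutual distances larger than $\delta$ in this seminorm. It is countable, and every element of $\Gamma$ lies within distance $\delta$ of it.

The letter $h$ always denotes an affine map from $\R$ to $\R^d$. We write $dh$ for Lebesgue measure in the variables $(h(t),\dot h)$, which does not depend on $t$. Let $N_J\in[0,\infty]$ be the best constant in
\begin{equation}\label{eq:NJ}
\sum_{Y\in\Gamma_J}\int_{|h|_J\le\delta}\|f(\cdot,Y+h)\|_{*,J}^2\,dh\le N_J\|f\|_J^2,\qquad f\in\cB_\lambda .
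\end{equation}
The translations $f(t,x)\mapsto f(t,x+h(t))$ preserve $\cB_\lambda$ and all the norms $\|\cdot\|_J$. Hence \eqref{eq:NJ} holds with the same constant for any other ball of radius $\delta$ in the variable $h$.

\medskip\noindent{\it Step 1} (comparison with $\Gamma_J$). Let $\nu$ be a measure on pairs $(X,h)$ with $X\in\Gamma$ and $|h|_J\le\delta$. Assume that its image under $(X,h)\mapsto(X+h,\dot X+\dot h)(t_J)$ is at most $\Leb^{2d}$. We claim that
\begin{equation}\label{eq:comparison}
\int\|f(\cdot,X+h)\|_{*,J}^2\,d\nu\le CN_J\|f\|_J^2 .
\end{equation}
Given $X$, let $Y(X)$ be the first element of $\Gamma_J$, in a fixed enumeration, with $|X-Y(X)|_J\le\delta$. By \eqref{eq:rigid2} we have $X+h=Y(X)+h'+r$ on $J$. Here $[r]_J\le1/\lambda$, and $h'$ is tangent to $X+h-Y(X)$ at $t_J$, so that $|h'|_J\le2\delta$. Lemma \ref{lem:taylor} gives
\[ \|f(\cdot,X+h)\|_{*,J}\le\sum_\alpha\frac{\lambda^{-|\alpha|}}{\alpha!}\|\partial^\alpha f(\cdot,Y(X)+h')\|_{*,J}. \]
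For fixed $Y\in\Gamma_J$, the image of $\nu$ restricted to $\{Y(X)=Y\}$ under $(X,h)\mapsto h'$ is at most $dh'$. Cover the ball of radius $2\delta$ by $C$ balls of radius $\delta$. By Minkowski's inequality, \eqref{eq:NJ} and \eqref{eq:bernstein}, the square root of the left side of \eqref{eq:comparison} is at most
\[ (CN_J)^{1/2}\sum_\alpha\frac{\lambda^{-|\alpha|}}{\alpha!}\|\partial^\alpha f\|_J\le e^{2d}(CN_J)^{1/2}\|f\|_J . \]

\medskip\noindent{\it Step 2} (orthogonality). Divide $J$ into $L$ equal intervals $J_1,\dots,J_L$. Fix a Schwartz function $\phi\ge0$ on $\R^d$, with $\phi\ge1$ on the unit ball and $\hat\phi$ supported in $\{|\xi|\le1/4\}$. Define the weight
\[ \Theta(h)=\phi\big(h(t_J)/\delta\big)\,\phi\big(|J|\dot h/\delta\big), \]
which is at least $1$ when $|h|_J\le\delta$. We claim that, for every continuous path $Y$,
\begin{equation}\label{eq:orth}
\int\|f(\cdot,Y+h)\|_{*,J}^2\,\Theta\,dh\le Cq^2\sum_{i=1}^L\int\|f(\cdot,Y+h)\|_{*,J_i}^2\,\Theta\,dh .
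\end{equation}
We may assume $t_J=0$. For $t,t'\in J$, consider
\begin{equation}\label{eq:correlation}
\int f\big(t,Y(t)+h(t)\big)\,f\big(t',Y(t')+h(t')\big)\,\Theta(h)\,dh .
\end{equation}
Expand the first factor in frequencies $\xi$, and the second one, which equals its conjugate, in frequencies $\xi'$. The integral in $h$ produces the factor
\[ \hat\phi\big(\delta(\xi'-\xi)\big)\,\hat\phi\big(\delta(t'\xi'-t\xi)/|J|\big). \]
Where this factor does not vanish,
\[ \frac\lambda2|t-t'|\le|t-t'||\xi|\le|t\xi-t'\xi'|+t'|\xi-\xi'|\le\frac{|J|}{2\delta}. \]
Thus \eqref{eq:correlation} is zero when $|t-t'|>|J|/L$. It follows that the functions $S_i(h)=\int_{J_i}f(t,Y(t)+h(t))\,dt$ and $S_{i'}(h)$ are orthogonal in $L^2(\Theta\,dh)$ when $|i-i'|\ge2$. For every dyadic block $B$ of these intervals we therefore have
\[ \int\Big|\sum_{J_i\subseteq B}S_i\Big|^2\Theta\,dh\le3\sum_{J_i\subseteq B}\int|S_i|^2\,\Theta\,dh . \]
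Each $J_i$ lies in $q+1$ blocks, so \eqref{eq:orth} follows from \eqref{eq:chaining}.

\medskip\noindent{\it Step 3} (change of scale). We show that
\begin{equation}\label{eq:recursion}
N_J\le C_0\,q^2\max_iN_{J_i},\qquad C_0=C_0(d).
\end{equation}
Let $\nu$ be the product of the counting measure on $\Gamma_J$ and of $dh$ restricted to $\{|h|_J\le\delta\}$. We check that $7^{-2d}\nu$ satisfies the assumptions of Step 1 on each $J_i$. First, $|h|_{J_i}\le|h|_J\le\delta$. Next, the density of the image of $\nu$ at time $t_0=t_{J_i}$ is the number of pairs $(Y,h)$ for which $Y+h$ has a prescribed position and velocity at $t_0$.

Let $(Y_1,h_1)$ and $(Y_2,h_2)$ be two such pairs. Then $h_2-h_1$ is tangent to $Y_1-Y_2$ at $t_0$, and
\[ |(Y_1-Y_2)(t_0)|+|J|\,|(\dot Y_1-\dot Y_2)(t_0)|\le2|h_2-h_1|_J\le4\delta=\Lambda/\lambda . \]
By \eqref{eq:rigid2} on $J$, we get $|Y_1-Y_2|_J\le2\delta+1/\lambda\le3\delta$. Since $\Gamma_J$ is $\delta$-separated, a comparison of volumes shows that there are at most $7^{2d}$ such pairs. Step 1 now gives
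\[ \sum_{Y\in\Gamma_J}\int_{|h|_J\le\delta}\|f(\cdot,Y+h)\|_{*,J_i}^2\,dh\le CN_{J_i}\|f\|_{J_i}^2 . \]
By translating $f$, the same bound holds for every ball $\{|h-h_n|_J\le\delta\}$. As $\phi$ decays rapidly, $\Theta$ is bounded by a combination of indicator functions of such balls, with non-negative coefficients whose sum is at most $C$. The bound therefore holds with $\Theta\,dh$ in place of the ball. Summing \eqref{eq:orth} over $Y\in\Gamma_J$, and using $\sum_i\|f\|_{J_i}^2=\|f\|_J^2$, we obtain \eqref{eq:recursion}.

\medskip\noindent{\it Step 4} (smallest scale and conclusion). Suppose that $\delta/L<|J|\le\delta$, and fix $t\in J$ and $y\in\R^d$. If $Y(t)+h(t)=y$ with $|h|_J\le\delta$, then
\[ |Y(t_J)-y|+|J||\dot Y(t_J)|\le(1+2R)\delta,\qquad|\dot h|\le L . \]
The first condition is met by at most $(3+4R)^{2d}$ elements $Y$ of $\Gamma_J$. Changing variables from $h$ to $(y,\dot h)$, and using $\|g\|_{*,J}^2\le|J|\int_J|g|^2$, we find $N_J\le C(d,L,R)/\lambda$.

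Starting from $I$, intervals of this size are reached after $n$ subdivisions, with $L^n\le\lambda|I|\le\lambda$. By \eqref{eq:recursion},
\[ N_I\le C(d,L,R)\,\lambda^{-1}(C_0q^2)^n\le C(d,L,R)\,\lambda^{-1+\frac1q\log_2(C_0q^2)} . \]
Choose $q$ so that the exponent is at most $\eps-1$. The proposition follows from Step 1, with $J=I$ and $\nu=\mu\otimes\delta_{h=0}$.
\end{proof}

For non-degenerate noise and no force, the averaging in $v$ is performed by the noise itself.

\begin{lemma}\label{lem:kolmogorov}
Let $\sigma$ be invertible and $X_t=x+tv+\sigma\int_0^tW_{t'}\,dt'$. If $f$ is bounded, with spectrum in $\{\lambda/2\le|\xi|\le2\lambda\}$ and $\lambda=2^j\ge2$, then
\[ \E\|f(\cdot,X)\|_{*,[0,T]}^2\le C(d,\sigma,T)\,j^2\lambda^{-1}\|f\|_\infty^2 . \]
\end{lemma}

\begin{proof}
Let $t<t'$. Given $X_t$, the variable $X_{t'}$ is Gaussian with covariance $\gamma\sigma\sigma^*$, where
\[ \gamma=\tfrac14(t'-t)^2t+\tfrac13(t'-t)^3\ge\tfrac14(t'-t)^2t' . \]
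By the decay of the heat semigroup on functions with spectrum in an annulus \cite[Lemma 2.4]{BCD}, we have $|\E[f(t',X_{t'})\mid X_t]|\le Ce^{-c\gamma\lambda^2}\|f\|_\infty$. Hence, for every interval $B$,
\[ \E\Big|\int_Bf(t,X_t)\,dt\Big|^2\le C\|f\|_\infty^2\int_B\int_0^{t'}e^{-c\lambda^2(t'-t)^2t'/4}\,dt\,dt'\le\frac{C\|f\|_\infty^2}\lambda\int_B\frac{dt'}{\sqrt{t'}} . \]
Apply \eqref{eq:chaining} with $q=j$. The last term there is at most $8(T\|f\|_\infty/\lambda)^2$.
\end{proof}

\subsection{Proof of well-posedness results}\label{sec:proofs}

We may assume $s<1$. Fix $R\ge1$ and, given a solution $Z$, let $\Omega_R=\{\sup_t|Z_t|\le R\}$. Multiplying $F$ by a smooth cut-off function equal to $1$ on $\{|x|\le R\}$ does not affect the equation on $\Omega_R$. From now on $F$ denotes this product. It is bounded, and it lies in $L^2_t(H^s_x)$, respectively in $L^\infty_t(C^s_x)$.

Let $F=\sum_{j\ge0}F_j$ be its Littlewood-Paley decomposition. The spectrum of $F_j$ is contained in $\{|\xi|\le2^{j+1}\}$, and also in $\{|\xi|\ge2^{j-1}\}$ if $j\ge1$. The partial sums $F_{\le j}$ are uniformly bounded, and we put $F_{\le-1}=0$.

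\begin{definition}[good paths]
Let $I\subseteq[0,T]$ be a compact interval, $\omega\in C(I;\R^d)$ and $A,\beta>0$. A path $X\in C^1(I;\R^d)$ is $(A,\beta)$-good for $\omega$ if:
\begin{enumerate}[i)]
\item $|(X,\dot X)|\le R$, and $\dot X-\omega$ is absolutely continuous with derivative $b(\cdot,X,\dot X)$;
\item $F_{\le j}(\cdot,X)\to F(\cdot,X)$ in $L^1(I)$;
\item for every $j\ge0$, \ $\displaystyle\sum_\alpha\frac{2^{-j|\alpha|}}{\alpha!}\|\Phi(\dot X)\,\partial^\alpha F_j(\cdot,X)\|_{*,I}\le A2^{-j\beta}$.
\end{enumerate}
\end{definition}

These conditions are Borel in $(X,\omega)$. They are preserved by restricting to subintervals and by adding a constant to $\omega$.

\begin{lemma}\label{lem:good}
Given $A$ and $\beta\ne1$, there is a constant $K\ge1$, independent of $I$ and $\omega$, with the following properties.
\begin{enumerate}[i)]
\item If $\beta>1$, two $(A,\beta)$-good paths for the same $\omega$ satisfy
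\[ \sup_I\big|(X-Y,\dot X-\dot Y)\big|\le K\big|(X-Y,\dot X-\dot Y)(\min I)\big| . \]
\item If $\beta<1$ and $|I|\le\lambda^{\beta-1}/(8\Lambda K)$, the $(A,\beta)$-good paths for $\omega$ form a $(\lambda,\Lambda)$-rigid family.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X,Y$ be good, $J\subseteq I$ and $D=[X-Y]_J$. We first show that
\begin{equation}\label{eq:osc}
\osc_J(\dot X-\dot Y)\le K_0\,D^{\min\{\beta,1\}} .
\end{equation}
We may assume $D>0$. Choose $k\ge0$ with $2^{-k-1}<D\le2^{-k}$, or $k=-1$ if $D>1$. The noise cancels in the difference $\dot X-\dot Y$, whose derivative is
\begin{align*}
&\sum_{j\le k}\Phi(\dot X)\big(F_j(\cdot,X)-F_j(\cdot,Y)\big)+\sum_{j>k}\big(\Phi(\dot X)F_j(\cdot,X)-\Phi(\dot Y)F_j(\cdot,Y)\big)\\
&\qquad+\big(\Phi(\dot X)-\Phi(\dot Y)\big)F_{\le k}(\cdot,Y)+G(\cdot,X,\dot X)-G(\cdot,Y,\dot Y).
\end{align*}
We estimate each part in the norm $\|\cdot\|_{*,J}$. By Lemma \ref{lem:taylor} with $\theta=2^jD$, the first sum contributes at most $AD\sum_{j\le k}2^{j(1-\beta)}$. The second sum contributes at most $2A\sum_{j>k}2^{-j\beta}$. Both quantities are bounded by $CAD^{\min\{\beta,1\}}$. The second line is pointwise at most $C(|X-Y|+|\dot X-\dot Y|)$, so it contributes at most $CD$. Since $D\le2R(1+T)$, this proves \eqref{eq:osc}.

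Let $t_0\in J$ and $D_0=|(X-Y)(t_0)|+|J||(\dot X-\dot Y)(t_0)|$. Integrating from $t_0$, we get
\begin{equation}\label{eq:D}
D\le2D_0+2|J|K_0D^{\min\{\beta,1\}} .
\end{equation}
If $\beta>1$ and $|J|\le1/(4K_0)$, this gives $D\le4D_0$. Statement i) follows by iterating over consecutive intervals of a fixed length.

For ii), take $K=\max\{K_0,1\}$ and suppose $D_0\le\Lambda/\lambda$. If we had $D>4\Lambda/\lambda$, then \eqref{eq:D} would give $D^{1-\beta}\le4|J|K\le\lambda^{\beta-1}$, that is $D\le1/\lambda$, a contradiction. So $D\le4\Lambda/\lambda$, and by \eqref{eq:osc}
\[ |J|\osc_J(\dot X-\dot Y)\le\frac{\lambda^{\beta-1}}{8\Lambda}\Big(\frac{4\Lambda}\lambda\Big)^\beta\le\frac1{2\lambda}. \qedhere \]
\end{proof}

We say that a solution $Z$ \emph{has order} $\beta>0$ if, a.s.\ on $\Omega_R$, we have $F_{\le j}(\cdot,X)\to F(\cdot,X)$ in $L^1(0,T)$ and
\begin{equation}\label{eq:order}
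\sup_{j,\alpha}\;2^{j\beta}\,2^{-(j+2)|\alpha|}\,\|\partial^\alpha F_j(\cdot,X)\|_{*,[0,T]}<\infty .
\end{equation}
To verify \eqref{eq:order} we use second moments. Suppose that, for some event $E$ and all $j,\alpha$,
\begin{equation}\label{eq:moment}
\E\big[\one_E\|\partial^\alpha F_j(\cdot,X)\|_{*,[0,T]}^2\big]\le C\,2^{-2j\gamma}\,2^{2(j+1)|\alpha|} .
\end{equation}
Then \eqref{eq:order} holds a.s.\ on $E$ for every $\beta<\gamma$, because the sum of the squares of its terms has finite integral over $E$.

\begin{lemma}\label{lem:weights}
If $Z$ has order $\beta$ and $0<\beta'<\beta$, then a.s.\ on $\Omega_R$ the path $X$ is $(A,\beta')$-good for $\sigma W$ on $[0,T]$, for some finite random $A$.
\end{lemma}

\begin{proof}
We only have to insert the factor $\Phi(V)$. Put
\[ Y^{j,\alpha}_t=\int_0^t\partial^\alpha F_j(t',X_{t'})\,dt',\qquad y_{j,\alpha}=2^{-j\beta}2^{(j+2)|\alpha|}, \]
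and let $\rho$ be the first time when $|Z|\ge R+1$. By It\^o's formula,
\[ \int_0^t\Phi(V_{t'})\,dY^{j,\alpha}_{t'}=\Phi(V_t)Y^{j,\alpha}_t-\int_0^t(\cL\Phi)(t',Z_{t'})Y^{j,\alpha}_{t'}\,dt'-\mathcal M^{j,\alpha}_t . \]
Before $\rho$, the first two terms on the right are at most $C\sup|Y^{j,\alpha}|$. The last one is a continuous local martingale, whose quadratic variation grows at rate at most $C|Y^{j,\alpha}|^2$.

Fix an integer $n$, and stop $\mathcal M^{j,\alpha}$ at $\rho$ or when $|Y^{j,\alpha}|$ reaches $(n+1)y_{j,\alpha}$. By Doob's inequality, the stopped martingales $\widetilde{\mathcal M}^{j,\alpha}$ satisfy
\[ \E\sum_{j,\alpha}2^{-2j(\beta-\beta')}4^{-|\alpha|}\,y_{j,\alpha}^{-2}\sup_t|\widetilde{\mathcal M}^{j,\alpha}_t|^2<\infty . \]
No stopping occurs on the part of $\Omega_R$ where $\sup|Y^{j,\alpha}|\le ny_{j,\alpha}$ for all $j,\alpha$. As $n\to\infty$, these events exhaust $\Omega_R$ up to a null set. Hence, a.s.\ on $\Omega_R$, there is a finite $A'$ with
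\[ \|\Phi(V)\partial^\alpha F_j(\cdot,X)\|_{*,[0,T]}\le A'2^{-j\beta'}2^{(j+3)|\alpha|}\qquad\text{for all }j,\alpha . \]
We can take $A=e^{8d}A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degenerate}]
Let $Z$ be a regular solution, with densities bounded by $M$. For every Borel function $f$,
\begin{equation}\label{eq:trivial}
\E\Big[\one_{\Omega_R}\int_0^T|f(t,X_t)|^2dt\Big]\le CMR^d\|f\|_{[0,T]}^2 .
\end{equation}
Both $F_j$ and $F-F_{\le j}$ have $L^2$ norm at most $C2^{-js}$. Thus \eqref{eq:trivial} gives $F_{\le j}(\cdot,X)\to F(\cdot,X)$ in $L^1$, a.s.\ on $\Omega_R$. With \eqref{eq:bernstein}, it also gives \eqref{eq:moment} for $E=\Omega_R$ and $\gamma=s$. If $\beta^*$ is the supremum of the orders of $Z$, we have shown that $\beta^*\ge s$. We claim that
\begin{equation}\label{eq:bootstrap}
\beta^*\ge s+\tfrac12\min\{\beta^*,1\}.
\end{equation}

Let $0<\beta<\min\{\beta^*,1\}$ and $\eps>0$. Let $E_A$ be the event that $X$ is $(A,\beta)$-good for $\sigma W$ on $[0,T]$. By Lemma \ref{lem:weights}, these events exhaust $\Omega_R$ as $A\to\infty$, up to a null set. Fix $A$, and take $K$ from Lemma \ref{lem:good} and $\Lambda$ from Proposition \ref{prop:averaging}. For $\lambda=2^j$, divide $[0,T]$ into
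\[ n=\lceil8\Lambda KT\lambda^{1-\beta}\rceil \]
equal intervals. Since $\beta>0$, their length is at least $\Lambda/\lambda$ when $j$ is large.

Let $I=[t_0,t_1]$ be one of them, and let $\omega=\sigma(W-W_{t_0})|_I$. By Lemma \ref{lem:good}, the set $\Gamma_\omega$ of $(A,\beta)$-good paths for $\omega$ on $I$ is $(\lambda,\Lambda)$-rigid. It contains $X|_I$ on the event $E_A$. Since $Z_{t_0}$ is independent of $\omega$, its conditional law given $\omega$ is at most $M\Leb^{2d}$. We may therefore apply Proposition \ref{prop:averaging} to $M^{-1}$ times the conditional law of $X|_I$ given $\omega$, restricted to $\Gamma_\omega$. Taking expectations, we obtain
\[ \E\big[\one_{E_A}\|f(\cdot,X)\|_{*,I}^2\big]\le C\lambda^{\eps-1}\|f\|_I^2,\qquad f\in\cB_\lambda . \]
Adding over the $n$ intervals, by the Cauchy-Schwarz inequality,
\[ \E\big[\one_{E_A}\|f(\cdot,X)\|_{*,[0,T]}^2\big]\le Cn\lambda^{\eps-1}\|f\|_{[0,T]}^2\le C\lambda^{\eps-\beta}\|f\|_{[0,T]}^2 . \]
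Take as $f$ the components of $\partial^\alpha F_j$, and use \eqref{eq:trivial} for the finitely many small $j$. We get \eqref{eq:moment} with $E=E_A$ and $\gamma=s+(\beta-\eps)/2$. As $A$, $\eps$ and $\beta$ are arbitrary, \eqref{eq:bootstrap} follows.

If $\beta^*\le1$, then \eqref{eq:bootstrap} gives $\beta^*\ge2s>1$, which is absurd. Hence $\beta^*>1$, and \eqref{eq:bootstrap} gives $\beta^*\ge s+1/2$. Fix $\beta\in(1,s+1/2)$. By Lemma \ref{lem:weights}, every regular solution is $(A,\beta)$-good for some $A$, a.s.\ on $\Omega_R$. By Lemma \ref{lem:good} i), two regular solutions with the same noise and the same initial value coincide a.s.\ on the event that both stay in the ball of radius $R$. Letting $R\to\infty$ proves pathwise uniqueness.

Under \eqref{eq:growth}, Proposition \ref{prop:transfer} now applies. By Fubini's theorem, for a.e.\ $\omega$ and $\bar u$-a.e.\ $z$, the path $\bZ(z,\omega)$ starts at $z$ and is $(A,\beta)$-good for $\sigma\omega$, for every sufficiently large integer $R$ and some $A$ depending on $R$. Choosing first $R$ and then $A$ large, we obtain a set of points $z$ of measure as close to $1$ as we wish. On this set $\bZ(\cdot,\omega)$ is Lipschitz, by Lemma \ref{lem:good} i).
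\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Now $\|F_j\|_\infty\le C2^{-js}$, and $F_{\le j}(t,\cdot)\to F(t,\cdot)$ uniformly, for a.e.\ $t$. Consider first the process with $b=0$. Conditioning on its initial value, and using Lemma \ref{lem:kolmogorov} and \eqref{eq:bernstein}, we see that it satisfies \eqref{eq:moment} for every $\gamma<s+1/2$.

Let $Z$ be any solution. By Girsanov's theorem there is an equivalent probability under which $Z$ is a process with $b=0$, up to its exit time from the ball of radius $R+1$. Property \eqref{eq:order} is an almost sure one, so $Z$ has order $\beta$ for every $\beta<s+1/2$. Pathwise uniqueness follows from Lemmas \ref{lem:weights} and \ref{lem:good} as above.

The drift is continuous in $z$ for a.e.\ $t$. If it has linear growth, the usual compactness argument gives a solution from every initial point. This solution is strong by the theorem of Yamada and Watanabe.
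\end{proof}

\appendix
\section{Non-uniqueness below half a derivative}\label{app}

We prove Theorem \ref{thm:sharp} in three steps. First we build a random force in dimension one, made of layers which accumulate at time $0$. Next we show that each layer, with high probability, raises the distance between two trajectories to the scale on which the following layer acts. Finally we let the initial distance tend to zero.

\subsection{Construction}

Fix $R\ge3$ and $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\int\chi=1/2$. For $n\ge n_0$, where $n_0=n_0(R)$ is large, put
\[ t_n=2^{-n},\qquad\delta_n=e^{-n^2},\qquad\lambda_n=e^{n^2+4n},\qquad\ell_n=\frac1{4R\lambda_n}. \]
The $n$-th layer consists of $M_n$ kicks, each of duration $\ell_n$ and amplitude $a_n$, where
\[ M_n=\lfloor e^{-5n}/\ell_n\rfloor\ \text{ in case (A)},\qquad M_n=\lceil(\delta_n/\ell_n)^2\rceil\ \text{ in case (B)},\qquad a_n=\frac{\delta_n}{\ell_n\sqrt{M_n}}. \]
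In both cases $a_n\le1$ and $M_n\ge e^{8n}$, and the duration $\tau_n=M_n\ell_n$ of the layer is at most $e^{-5n}$. In particular, the intervals $I_n=[t_n,t_n+\tau_n]$ are disjoint.

Let $\mu_n$ be uniform on $[\lambda_n,2\lambda_n]$ and $\theta_{n,k}$ uniform on $[0,2\pi]$, all independent. For $(t,x)\in\R^2$ define
\[ g_n(t)=a_n\sum_{k=1}^{M_n}\chi\Big(\frac{t-t_n}{\ell_n}-k+1\Big)e^{\ii\theta_{n,k}},\qquad f(t,x)=\sum_{n\ge n_0}\Re\big(g_n(t)e^{\ii\mu_nx}\big). \]
Let $f^N$ be the sum restricted to $n_0\le n\le N$. Then $|f|\le1$. The $n$-th term is supported in $I_n\times\R$, and its norm in $C^s(\R^2)$ is at most $Ca_n\lambda_n^s$.

In case (A) we have $a_n=\lambda_n^{-1/2+o(1)}$, so $f\in C^s(\R^2)$ for every $s<1/2$. In case (B) we have $\tau_n=\lambda_n^{-1+o(1)}$, so
\[ \int\|f(t,\cdot)\|_{C^s}^p\,dt\le C\sum_n\tau_n\lambda_n^{sp}<\infty\qquad\text{whenever }sp<1 . \]
Both statements hold for every value of the random parameters.

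\subsection{Separation}

\begin{lemma}\label{lem:separation}
If $n_0$ is large enough, there is $c_0>0$ with the following property. Let $N\ge n_0$, $\kappa\in[1/4,1]$, $x\in\R$, and let $w\in C([0,1])$ satisfy $|w|\le R-2$. Let $(X,U)$ and $(\tilde X,\tilde U)$ be the solutions of
\[ \dot X=U+w(t),\qquad\dot U=\kappa f^N(t,X) \]
which start from $(x,0)$ and from $(x,\delta_{N+1})$. Then $\sup_{[0,1]}|\tilde X-X|\ge c_0$ with probability at least $9/10$.
\end{lemma}

\begin{proof}
Both paths have speed at most $R$. Put $\Delta=\tilde X-X$ and consider the events
\[ H_n=\big\{|\Delta(t_n)|\ge1/\lambda_n,\quad|\Delta(t_n)|+|\dot\Delta(t_n)|\le e^{-n}\delta_n\big\}. \]
The event $H_N$ is certain, because $\Delta(t)=\delta_{N+1}t$ up to time $t_N$. We show that, conditionally on the layers of index larger than $n$ and on $H_n$, the event $H_{n-1}$ has probability at least $1-Cn^{-2}$. Summing over $n$, we then obtain the lemma with $c_0=1/\lambda_{n_0-1}$.

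Let $X^0$ and $\tilde X^0$ be the paths on $I_n$ obtained by switching off the force at time $t_n$. They are independent of the $n$-th layer. We drop the index $n$ from $g_n$, $\mu_n$ and $\theta_{n,k}$.

\medskip\noindent{\it Step 1} (the layer acts as on free paths). Let $S=\|ge^{\ii\mu X^0}\|_{*,I_n}$, and define $\tilde S$ in the same way. Given $\mu$, the integrals over the individual kicks are independent, centered and bounded by $a_n\ell_n$. Doob's inequality gives $\E S^2\le CM_na_n^2\ell_n^2=C\delta_n^2$. Hence $S,\tilde S\le n\delta_n$ with probability at least $1-Cn^{-2}$.

On this event let $r=X-X^0$, so that
\[ \dot r(t)=\kappa\Re\int_{t_n}^tg\,e^{\ii\mu X^0}e^{\ii\mu r},\qquad\|e^{\ii\mu r}-1\|_{BV(I_n)}\le4\lambda_n\tau_n\sup_{I_n}|\dot r| . \]
We have $\lambda_n\tau_nS\le ne^{-n}$. By \eqref{eq:algebra}, it follows first that $\sup_{I_n}|\dot r|\le2S$. It follows next that dropping the factor $e^{\ii\mu r}$ changes $\dot r$ by at most $8n^2e^{-n}\delta_n$. The same holds for $\tilde X$. Therefore
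\begin{equation}\label{eq:layer}
\sup_{I_n}|\dot\Delta|\le5n\delta_n,\qquad|\dot\Delta(t_n+\tau_n)-\Sigma|\le17n^2e^{-n}\delta_n,
\end{equation}
where
\[ \Sigma=\kappa\Re\int_{I_n}g\,\big(e^{\ii\mu\tilde X^0}-e^{\ii\mu X^0}\big)\,dt=\sum_{k=1}^{M_n}\Re\big(c_ke^{\ii\theta_k}\big) \]
and the coefficients $c_k$ do not depend on the phases $\theta_k$.

\medskip\noindent{\it Step 2} (the two paths receive different impulses). Put $\zeta=|e^{\ii\mu\Delta(t_n)}-1|$. On $H_n$, the variable $\mu\Delta(t_n)$ is uniform on an interval of length at least $1$. Thus $\zeta\ge n^{-2}$ with probability at least $1-Cn^{-2}$.

During one kick, $\mu X^0$ varies by at most $2\lambda_nR\ell_n=1/2$. During the whole layer, $\mu(\tilde X^0-X^0)$ varies by at most $2\lambda_n\tau_ne^{-n}\delta_n\le2e^{-2n}$. Hence, when $\zeta\ge n^{-2}$,
\[ \tfrac1{32}\,a_n\ell_n\zeta\le|c_k|\le a_n\ell_n\zeta\qquad\text{for every }k . \]
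Given $\mu$, the variable $\Sigma$ is then a sum of $M_n$ independent symmetric terms of comparable size, and its standard deviation is at least $c\,\zeta\delta_n$. By the Berry-Esseen inequality,
\[ \P\big(|\Sigma|\le n^{-4}\delta_n\,\big|\,\mu\big)\le C\big(n^{-4}/\zeta+M_n^{-1/2}\big)\le Cn^{-2}. \]

\medskip\noindent{\it Step 3} (free flight). By \eqref{eq:layer} and Step 2, with probability at least $1-Cn^{-2}$, at the end of the layer we have
\[ \tfrac12n^{-4}\delta_n\le|\dot\Delta|\le5n\delta_n,\qquad|\Delta|\le2e^{-n}\delta_n . \]
From then until $t_{n-1}$, that is, for a time at least $2^{-n-1}$, the derivative $\dot\Delta$ is constant. Consequently, for $n$ large,
\[ |\Delta(t_{n-1})|\ge\big(2^{-n-2}n^{-4}-2e^{-n}\big)\delta_n\ge e^{-n}\delta_n\ge1/\lambda_{n-1}, \]
\[ |\Delta(t_{n-1})|+|\dot\Delta(t_{n-1})|\le11n\delta_n\le e^n\delta_n=e^{-(n-1)}\delta_{n-1}. \]
This is the event $H_{n-1}$.
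\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

{\bf Time-dependent forces.} Let $Z_0$ be uniform on $[0,1]^{2d}$, and let $Z_0$, $W$ and the random force be independent. Choose $R$ so that $w(t)=V_0^1+(\sigma W_t)^1$ satisfies $\sup_{[0,1]}|w|\le R-2$ with probability at least $9/10$. Put $F(t,x)=f(t,x^1)e_1$, which is a gradient in $x$, and define $F^N$ from $f^N$ in the same way.

Let $Z^N$ and $\tilde Z^N$ solve \eqref{eq:intro} with force $F^N$ and noise $W$, starting from $Z_0$ and from $Z_0+(0,\delta_{N+1}e_1)$. Apply Lemma \ref{lem:separation} with $\kappa=1$, conditionally on $(Z_0,W)$. For every $N$, the event
\[ \Big\{\sup_t|\tilde X^N_t-X^N_t|\ge c_0\Big\} \]
has probability at least $81/100$. By Fatou's lemma, there is a realization of the force for which its conditional probability exceeds $4/5$ for infinitely many $N$. We fix such a realization, and keep only these $N$.

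For fixed noise the flow of $F^N$ preserves volume, so all the densities of $Z^N$ and $\tilde Z^N$ are bounded by $1$. Since $|F^N|\le1$, the laws of $(Z^N,\tilde Z^N,W)$ are tight. Let $(Z,\tilde Z,W)$ be a limit in law. Then $W$ is a Wiener process for the filtration generated by this triple, and $Z_0=\tilde Z_0$. The force is bounded and continuous in $x$, and $F^N=F$ for $t\ge t_N$. Hence $Z$ and $\tilde Z$ are regular solutions of \eqref{eq:intro}. The event above is closed, so $Z\ne\tilde Z$ with probability at least $4/5$.

\medskip\noindent{\bf The case $\sigma=0$.} There are a rational time $t$ and disjoint balls $B,\tilde B$ such that the event $\{Z_t\in B,\ \tilde Z_t\in\tilde B\}$ has positive probability. As there is no noise, $Z$ and $\tilde Z$ remain regular solutions after conditioning on this event. Their marginals are two regular solutions of the FPE, which agree at time $0$ and differ at time $t$.

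\medskip\noindent{\bf Autonomous forces.} Let $\sigma=0$ and $d\ge2$, take $R=3$ and $f$ as in case (A), and put $F(x)=f(x^2,x^1)e_1$. Let the coordinates of $Z_0$ be independent and uniform, with $x^2\in[-1,0]$, $v^2\in[1,2]$ and all the others in $[0,1]$.

The second coordinate of the position, $t'=x^2+tv^2$, moves freely and covers $[0,1]$ before time $2$. As a function of $t'$, the first coordinate solves the equation of Lemma \ref{lem:separation}, with $\kappa=(v^2)^{-2}$ and $w=v^1/v^2$. We start $\tilde Z^N$ from the image of $Z_0$ under the map
\[ (x^1,v^1)\mapsto\big(x^1+\delta_{N+1}x^2,\;v^1+\delta_{N+1}v^2\big), \]
leaving the other coordinates unchanged. This map preserves volume and tends to the identity. Before the first layer it displaces the first coordinate by $\delta_{N+1}t'$, as required in the lemma. The rest of the argument is the same as above. \qed

\begin{thebibliography}{FFPV17}

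\bibitem[Amb04]{Amb} L.~Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. \textbf{158} (2004), 227--260.

\bibitem[BCD11]{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem[BBC16]{BBC} A.~Bohun, F.~Bouchut and G.~Crippa, \emph{Lagrangian flows for vector fields with anisotropic regularity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1409--1429.

\bibitem[Bou01]{Bou} F.~Bouchut, \emph{Renormalized solutions to the Vlasov equation with coefficients of bounded variation}, Arch. Ration. Mech. Anal. \textbf{157} (2001), 75--90.

\bibitem[BD01]{BD} F.~Bouchut and L.~Desvillettes, \emph{On two-dimensional Hamiltonian transport equations with continuous coefficients}, Differential Integral Equations \textbf{14} (2001), 1015--1024.

\bibitem[CG16]{CG} R.~Catellier and M.~Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. \textbf{126} (2016), 2323--2366.

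\bibitem[CJ10]{CJ} N.~Champagnat and P.-E.~Jabin, \emph{Well posedness in any dimension for Hamiltonian flows with non $BV$ force terms}, Comm. Partial Differential Equations \textbf{35} (2010), 786--816.

\bibitem[CdR17]{CdR} P.-E.~Chaudru de Raynal, \emph{Strong existence and uniqueness for degenerate SDE with H\"older drift}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017), 259--286.

\bibitem[CHR26]{CHR} M.~Colombo, E.~Hess-Childs and K.~Rowan, \emph{Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields}, arXiv:2608.05931.

\bibitem[CDL08]{CDL} G.~Crippa and C.~De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. \textbf{616} (2008), 15--46.

\bibitem[Dav07]{Dav} A.~M.~Davie, \emph{Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007), Art. ID rnm124.

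\bibitem[Dep03]{Dep} N.~Depauw, \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan}, C. R. Math. Acad. Sci. Paris \textbf{337} (2003), 249--252.

\bibitem[DL89]{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem[DLM91]{DLM} R.~J.~DiPerna, P.-L.~Lions and Y.~Meyer, \emph{$L^p$ regularity of velocity averages}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{8} (1991), 271--287.

\bibitem[FFPV17]{FFPV} E.~Fedrizzi, F.~Flandoli, E.~Priola and J.~Vovelle, \emph{Regularity of stochastic kinetic equations}, Electron. J. Probab. \textbf{22} (2017), no.~48.

\bibitem[Fig08]{Fig} A.~Figalli, \emph{Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients}, J. Funct. Anal. \textbf{254} (2008), 109--153.

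\bibitem[GLPS88]{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

\bibitem[Gut15]{Guth} L.~Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015), 147--153.

\bibitem[HR26]{HR} E.~Hess-Childs and K.~Rowan, \emph{Sharp pathwise nonuniqueness for additive SDEs}, arXiv:2604.23883.

\bibitem[JM15]{JM} P.-E.~Jabin and N.~Masmoudi, \emph{DiPerna-Lions flow for relativistic particles in an electromagnetic field}, Arch. Ration. Mech. Anal. \textbf{217} (2015), 1029--1067.

\bibitem[KS91]{KS} I.~Karatzas and S.~E.~Shreve, \emph{Brownian motion and stochastic calculus}, second ed., Springer, 1991.

\bibitem[KP80]{KP} H.~Kesten and G.~C.~Papanicolaou, \emph{A limit theorem for stochastic acceleration}, Comm. Math. Phys. \textbf{78} (1980), 19--63.

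\bibitem[LBL08]{LBL} C.~Le Bris and P.-L.~Lions, \emph{Existence and uniqueness of solutions to Fokker-Planck type equations with irregular coefficients}, Comm. Partial Differential Equations \textbf{33} (2008), 1272--1317.

\bibitem[Tre16]{Tre} D.~Trevisan, \emph{Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients}, Electron. J. Probab. \textbf{21} (2016), no.~22.

\bibitem[WZ16]{WZ} F.-Y.~Wang and X.~Zhang, \emph{Degenerate SDE with H\"older-Dini drift and non-Lipschitz noise coefficient}, SIAM J. Math. Anal. \textbf{48} (2016), 2189--2226.

\end{thebibliography}
\end{document}
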